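\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm, hyperref}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\eq}{eq}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\codim}{codim}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\wt}[1]{\widetilde{#1}}

\title{Bounding Betti Numbers by the Hilbert Function}
\author{Claude}
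\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\subset\P^N$ be an algebraic set cut out by forms of degree $\delta$, with arbitrary singularities and in any characteristic. We prove that the sum of its Betti numbers is at most $2\cdot36^N(N+1)!$ times the number of conditions that $X$ imposes on forms of degree $\delta$. The constant is optimal up to a factor exponential in $N$. As a consequence, Milnor--Thom estimates linear in the degree of a variety, previously known for the number of connected components, hold for all Betti numbers.
\end{abstract}

\maketitle

\section{Introduction}

The classical theorem of Ole\u{\i}nik--Petrovski\u{\i}, Thom and Milnor \cite{OP,Thom,Milnor} says that a real algebraic set defined by equations of degree $\delta$ in $N$ variables has total Betti number $O_N(\delta^N)$. The same order of magnitude holds for \'etale cohomology in every characteristic, by work of Wan and Zhang \cite{WZ} improving on Katz \cite{Katz}. These estimates treat every algebraic set as if it were as large as B\'ezout's theorem allows. For an $n$-dimensional variety $X$ one would like to replace $\delta^N$ by $\deg(X)\,\delta^{n}$, which can be far smaller.

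The need for such a bound arose in the polynomial method over varieties, where it was formulated for connected components by Basu and Sombra \cite[Conjecture 2.10]{BS}. Walsh \cite{Walsh} proved a variant of their conjecture. His results, like the earlier ones of Barone and Basu \cite{BB}, concern only the zeroth Betti number. Here we solve the problem for all Betti numbers. The natural measure of size turns out to be a single value of the Hilbert function $h_X(\delta)=\dim\,(k[x_0,\dots,x_N]/I_X)_\delta$, where $I_X$ is the radical ideal of $X$. Throughout, we put
$$c_N=2\cdot 36^N\,(N+1)!.$$

\begin{theorem}\label{thm:main}
Let $k$ be an algebraically closed field, let $\ell$ be a prime invertible in $k$, and let $X\subset\P^N_k$ be the common zero set of a collection of forms of degree $\delta\geq1$. Then
$$\sum_i\dim H^i(X,\F_\ell)\leq c_N\,h_X(\delta).$$
In particular, summing over the irreducible components $Z$ of $X$,
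\begin{equation}\label{eq:degree}
\sum_i\dim H^i(X,\F_\ell)\leq c_N\sum_Z\deg(Z)\binom{\delta+\dim Z}{\dim Z}.
\end{equation}
\end{theorem}

The equations need only define $X$ as a set, and nothing is assumed about their number or about the singularities of $X$. The constant $c_N$ cannot be replaced by anything smaller than $N!$; see Example \ref{ex:ci}.

\begin{remark}
The closest earlier results are the following.
\begin{enumerate}
\item For an irreducible variety $V\subset\CC^N$ of dimension $n$, let $\delta(V)$ be the least degree of a system of equations whose zero set has $V$ as a component. Walsh \cite[Theorem 1.4]{Walsh} constructs an algebraic set $X$ with $V$ as a component, $\deg X=O_N(\deg V)$, and $b_0(X(\R))=O_N(\deg(V)\,\delta(V)^n)$. He also shows \cite[Theorem 1.5]{Walsh} that $V(\R)$ meets $O_N(\deg(V)\deg(g)^n)$ components of the complement of a hypersurface $\{g=0\}$. Corollary \ref{cor:walsh} extends both topological estimates to homology in all degrees, with explicit constants. Our auxiliary set $X$ is controlled through its Hilbert function, and we make no claim about its total degree.

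\item Barone and Basu \cite{BB} bound $b_0$ in terms of the individual degrees of the equations, and they raise the question of higher Betti numbers. Basu and Rizzie \cite{BR} treat all Betti numbers in the case of two equations.

\item Bounds in terms of the degree alone have order $\deg(X)^{n+1}$. See Laszlo--Viterbo \cite{LV} and Zak \cite{Zak} for smooth varieties, and Basu--Parida \cite{BP} for connected components of certain singular ones. For degree $\delta$ hypersurface sections of a fixed projective variety $Y$ of dimension $m$, Pan, Zhang and Zhang \cite{PZZ} obtain the bound $3\deg(Y)\delta^m+C\delta^{m-1}$, with $C$ depending on $Y$. Inequality \eqref{eq:degree} has a worse leading constant, but it is uniform in the variety.
\end{enumerate}
\end{remark}

We deduce Theorem \ref{thm:main} from the stronger Theorem \ref{thm:equivalence}. There the B\'ezout number $\delta^N$ is replaced by the portion of it that $X$ absorbs. The proof realizes the cohomology of $X$ as a stalk of a perverse sheaf supported on the resultant hypersurface. A theorem of Massey and Sawin bounds this stalk by the multiplicities of the polar cycles of the resultant, and we estimate those by intersection theory.

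Section \ref{sec:def} fixes notation and records the results we quote. Section \ref{sec:proof} proves the two theorems. Section \ref{sec:gen} passes to affine sets, exponential sums, families and real sign conditions, and Section \ref{sec:further} contains examples and questions.

\section{Definitions and Conventions}\label{sec:def}

We fix an algebraically closed field $k$, a prime $\ell$ invertible in $k$, and integers $N,\delta\geq1$. We write $S=k[x_0,\dots,x_N]$ and $\Lambda=\F_\ell$, and we suppress Tate twists. Projective spaces parametrize lines. For a $k$-variety $T$, possibly reducible, set
$$b(T)=\sum_i\dim H^i_c(T,\Lambda).$$
This number is at least the corresponding sum with $\Q_\ell$ coefficients. If $T'\subset T$ is closed, the long exact sequence shows that each of $b(T)$, $b(T')$ and $b(T\setminus T')$ is at most the sum of the other two.

\begin{definition}
Let $W\neq0$ be a space of sections of a line bundle $L$ on an irreducible projective variety of dimension $m$. On a birational model where the base ideal of $W$ becomes $\mathcal O(-E)$, the class $P=L-E$ is base point free. We call $P$ the \textbf{moving part} of $W$ and $\vol(W)=P^m$ its \textbf{volume}. We set $\vol(0)=0$.

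For $W\subset S_\delta$, with base locus $\Bs(W)\subset\P^N$, the \textbf{equivalence} of the base locus is
$$\eq(W)=\delta^N-\vol(W).$$
\end{definition}

Thus $N$ general members of $W$ meet in $\delta^N-\eq(W)$ points off $\Bs(W)$, counted with multiplicity. The volume is monotone. Indeed, if $0\ne W'\subset W$, then on a common model $P-P'$ is effective, and therefore $P^m-P'^m=(P-P')\cdot\sum_i P^iP'^{m-1-i}\geq0$.

\begin{theorem}\label{thm:equivalence}
For every subspace $W\subset S_\delta$,
$$b(\Bs(W))\leq 3^{2N+1}\binom{2N}{N}\eq(W)\leq 2\cdot36^N\eq(W).$$
\end{theorem}

\begin{setting}[The universal system]\label{setting}
Let $M=\P^N\times\P^N$, with coordinates $x,y$ and hyperplane classes $H_1,H_2$. Put $L=\delta H_1+H_2$ and
$$\E=H^0(M,L)=S_\delta^{\oplus(N+1)},\qquad \nu=\dim\E.$$
We regard a point $g\in\E$ both as a system $(g_0,\dots,g_N)$ and as the form $\sum y_ig_i(x)$. Let
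$$\mathcal I=\{(x,g)\in\P^N\times\E \mid g_0(x)=\dots=g_N(x)=0\}.$$
This is a vector bundle over $\P^N$, of total dimension $\nu-1$. Let $\pi:\mathcal I\to\E$ be the projection, write $X_g=\pi^{-1}(g)$, and set
$$K=R\pi_*\Lambda[\nu-1].$$
Let $\mathcal P$ be the bundle of first order principal parts of $L$, which has rank $2N+1$. As $L$ is very ample, the jet map $\E\otimes\mathcal O_M\to\mathcal P$ is surjective. Its kernel is a vector bundle with total space
$$\mathcal N=\{(z,g)\in M\times\E\mid g\text{ vanishes to order at least }2\text{ at }z\},$$
again of dimension $\nu-1$. The embedding $M\subset\P(\E^*)$ places $\mathcal N$ inside $\P(T^*\E)=\P(\E^*)\times\E$. We write $C\subset T^*\E$ for the closed cone over $\mathcal N$. It is irreducible of dimension $\nu$.
\end{setting}

Passing from a system to the single form $\sum y_ig_i$ is the Cayley trick, which identifies the resultant with the discriminant of $(M,L)$; see \cite{GKZ}.

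We will quote four results. In the first two, $Y$ is a smooth irreducible $k$-variety.

\begin{theorem}[Beilinson \cite{Beilinson}, Saito \cite{Saito}]\label{thm:cc}
A constructible complex $A$ of $\Lambda$-modules on $Y$ has a singular support $SS(A)\subset T^*Y$, which is closed, conical and of pure dimension $\dim Y$. It also has a characteristic cycle $CC(A)$, an integral combination of the components of $SS(A)$. Both are compatible with restriction to open sets, and the following hold.
\begin{enumerate}
\item If $q:Z\to Y$ is proper and $Z$ is smooth, then every point of $SS(Rq_*\Lambda)$ has the form $(q(z),\xi)$ with $\xi\circ dq_z=0$.
\item If $Z\subset Y$ is a smooth closed subvariety, then $CC(\Lambda_Z[\dim Z])=[T_Z^*Y]$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Sawin {\cite[Theorem 1.4]{Sawin}}, extending Massey \cite{Massey}]\label{thm:sawin}
Let $A$ be a perverse sheaf of $\Lambda$-modules on $Y$, let $y\in Y$ be a closed point, and let $0\leq i<\dim Y$. Let $U\subset T^*Y$ be a subbundle of rank $i+1$, defined near $y$, whose fiber at $y$ is general. Then $\dim\mathcal H^{-i}(A)_y$ is at most the multiplicity at $y$ of the $i$-cycle obtained by pushing $\P(CC(A))\cap\P(U)$ forward to $Y$.
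\end{theorem}

\begin{theorem}[Segre classes {\cite[Proposition 4.2, Example 4.2.6, \S4.3]{Fulton}}]\label{thm:segre}
\leavevmode
\begin{enumerate}
\item If $q:Z\to Y$ is a proper morphism of irreducible varieties, then the multiplicity of the cycle $q_*[Z]$ at a closed point $y$ is $\int s(q^{-1}(y),Z)$.
\item For a closed subscheme $\Sigma$ of a smooth variety $Z$, the class $c(T_Z)\cap s(\Sigma,Z)$ depends only on the scheme $\Sigma$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Chardin \cite{Chardin}]\label{thm:chardin}
An irreducible variety $Z\subset\P^N$ of dimension $n$ satisfies $h_Z(\delta)\leq\deg(Z)\binom{\delta+n}{n}$.
\end{theorem}

\section{Proof of Theorems \ref{thm:equivalence} and \ref{thm:main}}\label{sec:proof}

We work in Setting \ref{setting}. The first two lemmas allow us to apply Theorem \ref{thm:sawin} to $K$.

\begin{lemma}\label{lem:perverse}
The complex $K$ is perverse.
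\end{lemma}

\begin{proof}
Let $\mathcal U\subset M\times\E$ be the open set where $\sum y_ig_i(x)\neq0$. It is smooth of dimension $2N+\nu$, and the projection $q:\mathcal U\to\E$ is affine because $L$ is ample. Artin's theorem \cite[\S4.1]{BBD} gives $Rq_!\Lambda[2N+\nu]\in{}^pD^{\geq0}$.

Let $\rho:(\P^N\times\E)\setminus\mathcal I\to\E$ be the projection. Forgetting $y$ makes $\mathcal U$ an $\A^N$-bundle over the source of $\rho$. Hence $Rq_!\Lambda=R\rho_!\Lambda[-2N]$, and so $R\rho_!\Lambda[\nu]\in{}^pD^{\geq0}$. Decomposing $\P^N\times\E$ into $\mathcal I$ and its complement yields a distinguished triangle
$$\bigoplus_{i=0}^N\Lambda_\E[\nu-1-2i]\longrightarrow K\longrightarrow R\rho_!\Lambda[\nu]\longrightarrow.$$
Both outer terms lie in ${}^pD^{\geq0}$, so $K$ does too. Since $\pi$ is proper and $\mathcal I$ is smooth of dimension $\nu-1$, the complex $K$ is Verdier self-dual. It therefore lies in ${}^pD^{\leq0}$ as well.
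\end{proof}

\begin{lemma}\label{lem:cc}
We have $CC(K)=[C]$.
\end{lemma}

\begin{proof}
Let $(x,g)\in\mathcal I$, and work in an affine chart containing $x$. The tangent space to $\mathcal I$ consists of the pairs $(v,g')$ with $g_i'(x)+(dg_i)_x(v)=0$ for all $i$. A covector $\xi\in\E^*$ that annihilates the image of $d\pi_{(x,g)}$ must kill every system vanishing at $x$. It follows that these covectors are exactly
\begin{equation}\label{eq:conormal}
\xi_{x,y}:g'\longmapsto\sum_i y_ig_i'(x),\qquad\text{where } y\in k^{N+1}\text{ and }\sum_i y_i(dg_i)_x=0.
\end{equation}
For $y\neq0$, the conditions $g(x)=0$ and $\sum y_i(dg_i)_x=0$ say that $((x,y),g)\in\mathcal N$, so $(g,\xi_{x,y})\in C$. A nonzero $y$ as in \eqref{eq:conormal} always exists, since the $N+1$ covectors $(dg_i)_x$ lie in a space of dimension $N$. Thus $(g,0)\in C$ as well. By Theorem \ref{thm:cc}(1) we get $SS(K)\subset C$, so $CC(K)=a[C]$ for an integer $a$.

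Fix $x\in\P^N$. The forms of degree $\delta$ vanishing at $x$ define a base point free system on the blow-up of $x$. Hence $N+1$ general such forms have no common zero on the blow-up, and they give a point $g\in\E$ for which $\pi^{-1}(g)$ is one reduced point. Being proper, $\pi$ is then a closed immersion over a neighborhood of $g$. Theorem \ref{thm:cc}(2) now gives $a=1$.
\end{proof}

Fix a nonzero point $f=(f_0,\dots,f_N)\in\E$, and let $\Sigma\subsetneq M$ be the zero scheme of its jet, a section of $\mathcal P$. Let $\wt M\to M$ be the blow-up of $\Sigma$, with exceptional divisor $D$. Classes on $M$ and their pullbacks are denoted by the same letters.

The next lemma rests on a formula for polar multiplicities. For $j=0$, that formula is the one of Aluffi and Cukierman \cite{AC} for the multiplicity of a discriminant.

\begin{lemma}\label{lem:polar}
For $0\leq j\leq2N$,
$$\dim H^j(X_f,\Lambda)\leq\int_{\wt M}L^j\,c(\mathcal P)\,\frac{D}{1+D}.$$
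\end{lemma}

\begin{proof}
Since $f\neq 0$, both sides vanish for $j=2N$, so assume $j<2N$. By proper base change, $H^j(X_f,\Lambda)=\mathcal H^{-i}(K)_f$ with $i=\nu-1-j$. Note that $i>0$, because $\nu\geq(N+1)^2$.

Apply Theorem \ref{thm:sawin} to the constant subbundle of $T^*\E$ given by a general subspace $U\subset\E^*$ of codimension $j$. By Bertini's theorem, $M_j=M\cap\P(U)$ is smooth and irreducible of codimension $j$ in $M$. By Lemma \ref{lem:cc}, the cycle to be pushed forward is the restriction $\mathcal N_j$ of the bundle $\mathcal N$ to $M_j$. The scheme-theoretic fiber of $\mathcal N_j\to\E$ over $f$ is $\Sigma_j=\Sigma\cap M_j$. Thus Theorem \ref{thm:segre}(1) gives
$$\dim H^j(X_f,\Lambda)\leq\int s(\Sigma_j,\mathcal N_j).$$
Since $\mathcal N$ is the kernel of a surjection from a trivial bundle onto $\mathcal P$, we have $c(T_{\mathcal N_j})=c(T_{M_j})\,c(\mathcal P)^{-1}$. By Theorem \ref{thm:segre}(2),
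$$s(\Sigma_j,\mathcal N_j)=c(\mathcal P)\cap s(\Sigma_j,M_j).$$
The preimage of $M_j$ in $\wt M$ is cut out by $j$ general members of a base point free system. So it has class $L^j$, has no component inside $D$, and maps birationally onto $M_j$. By birational invariance, $s(\Sigma_j,M_j)$ is the pushforward of $L^jD/(1+D)$.
\end{proof}

\begin{lemma}\label{lem:volume}
The class $B=L-D$ is base point free. If $W\subset S_\delta$ is the span of $f_0,\dots,f_N$, then
$$L^{2N}-B^{2N}\leq\binom{2N}{N}\eq(W).$$
\end{lemma}

\begin{proof}
Write $F=\sum y_if_i$. On each standard affine chart of $M$, the ideal of $\Sigma$ is generated by $F$ and its first partial derivatives. Hence $\Sigma$ is the base scheme of the space $J\subset H^0(M,L)$ spanned by
$$F,\qquad x_a\frac{\partial F}{\partial x_b},\qquad y_a\frac{\partial F}{\partial y_b}=y_af_b\qquad(0\leq a,b\leq N).$$
So $B$ is the moving part of $J$.

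The space $J$ contains $J'=W\otimes\langle y_0,\dots,y_N\rangle$. If $P$ is the moving part of $W$, then $P+H_2$ is the moving part of $J'$. By monotonicity of the volume,
$$B^{2N}\geq(P+H_2)^{2N}=\binom{2N}{N}\vol(W).$$
Finally, $L^{2N}=\binom{2N}{N}\delta^N$.
\end{proof}

\begin{lemma}\label{lem:estimate}
We have $b(X_f)\leq3^{2N+1}\left(L^{2N}-B^{2N}\right)$.
\end{lemma}

\begin{proof}
Put $A_1=L-H_1$ and $A_2=L-H_2$. The sequence $0\to\Omega_M\otimes L\to\mathcal P\to L\to0$ and the Euler sequences give
$$c(\mathcal P)=\frac{(1+A_1)^{N+1}(1+A_2)^{N+1}}{1+L}.$$
Sum Lemma \ref{lem:polar} over $j$, and expand $1/(1+D)=1/(1+L-B)$ in powers of $B$. This gives
\begin{equation}\label{eq:sum}
b(X_f)\leq\sum_{t=0}^{2N-1}\int_{\wt M}D\,B^t\,\frac{(1+A_1)^{N+1}(1+A_2)^{N+1}}{(1-L^2)(1+L)^{t+1}}.
\end{equation}
Set $v_t=D\cdot B^t\cdot L^{2N-1-t}$. The divisor $D$ is effective, and the classes $B$, $A_1$, $A_2$, $L-A_1$ and $L-A_2$ are nef. Therefore
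$$0\leq D\cdot B^t\cdot\mu\leq v_t$$
for every monomial $\mu$ of degree $2N-1-t$ in $A_1,A_2,L$. So the $t$-th term of \eqref{eq:sum} is at most $v_t$ times the coefficient of $z^{2N-1-t}$ in
$$\phi_t(z)=\frac{(1+z)^{2N+2}}{(1-z^2)(1-z)^{t+1}}.$$
This series has nonnegative coefficients, so the coefficient in question is at most
$$2^{2N-1-t}\,\phi_t(1/2)=2^{2N}\left(\tfrac32\right)^{2N+2}\cdot\tfrac43=3^{2N+1}.$$
As $D=L-B$, the sum $\sum_t v_t$ telescopes to $L^{2N}-B^{2N}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equivalence}]
The second inequality holds because $\binom{2N}{N}\leq4^N/2$. If $W=0$, then $b(\Bs(W))=N+1$ and $\eq(W)=\delta^N$, so the first inequality is clear.

Suppose $W\neq0$. Then $N+1$ general elements $f_0,\dots,f_N\in W$ have no common zero as sections of the moving part of $W$, since it is a base point free system on a variety of dimension $N$. Their span thus has the same base locus, as a set, and the same volume as $W$. Now apply Lemmas \ref{lem:estimate} and \ref{lem:volume}.
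\end{proof}

It remains to compare the equivalence with the codimension. The following is a projective analogue of Lech's inequality between multiplicity and colength \cite{Lech}. The proof uses the standard passage to initial monomials, as in \cite{KK}.

\begin{lemma}\label{lem:lech}
If $W\subset S_\delta$ has codimension $h$, then $\eq(W)\leq(N+1)!\,h$.
\end{lemma}

\begin{proof}
Send a monomial $x_0^{a_0}\cdots x_N^{a_N}$ to the point $u\in\Z^N$ with $u_i=a_i+\dots+a_N$ for $1\le i\le N$. This identifies the monomials of degree $\delta$ with the lattice points of
$$\Delta=\{\delta\geq u_1\geq\dots\geq u_N\geq0\}.$$
The hyperplanes $u_i\in\Z$ and $u_i-u_j\in\Z$ divide $\R^N$ into unimodular simplices, with vertex sets
$$u,\quad u+e_{\tau(1)},\quad\dots,\quad u+e_{\tau(1)}+\dots+e_{\tau(N)}\qquad(u\in\Z^N,\ \tau\in\mathfrak S_N).$$
Every lattice point is a vertex of $(N+1)!$ of these simplices, and $\Delta$ is a union of $\delta^N$ of them.

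Fix a monomial order. The initial monomials of elements of $W$ account for all but $h$ lattice points of $\Delta$. Let $r$ be the number of simplices in $\Delta$ all of whose vertices are such initial monomials. Then $r\geq\delta^N-(N+1)!\,h$.

For each of these $r$ simplices $\sigma$, the dilate $m\sigma$ has $\binom{m-1}{N}$ interior lattice points. Each is a sum of $m$ vertices of $\sigma$, and so is the initial monomial of a product of $m$ elements of $W$. Hence the span $W^m$ of all such products has dimension at least $r\binom{m-1}{N}$. For $W\neq0$, the space $W^m$ embeds in the sections of $mP$, where $P$ is the moving part. Since $P$ is nef, asymptotic Riemann--Roch gives
$$\dim W^m\leq\vol(W)\,\frac{m^N}{N!}+O(m^{N-1}).$$
Letting $m\to\infty$ shows that $\vol(W)\geq r$. This also holds for $W=0$, where $r=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Theorem \ref{thm:equivalence} and Lemma \ref{lem:lech} give
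\begin{equation}\label{eq:codim}
b(\Bs(W))\leq c_N\codim(W,S_\delta)
\end{equation}
for every $W\subset S_\delta$. Take $W=(I_X)_\delta$. Its codimension is $h_X(\delta)$, and its base locus is $X$ by hypothesis. Inequality \eqref{eq:degree} follows from $h_X(\delta)\leq\sum_Zh_Z(\delta)$ and Theorem \ref{thm:chardin}.
\end{proof}

\section{Generalizations}\label{sec:gen}

The right side of \eqref{eq:codim} can only decrease when equations are added. This makes the bound easy to carry over to other settings. For a subset $T\subset\A^N(k)$, let $h_T(\delta)$ be the dimension of the space of functions on $T$ given by polynomials of degree at most $\delta$. It equals the Hilbert function of the projective closure of $T$.

\begin{corollary}\label{cor:affine}
If $X\subset\A^N$ is cut out by polynomials of degree at most $\delta$, then $b(X)\leq2c_Nh_X(\delta)$.
\end{corollary}

\begin{proof}
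Let $W\subset S_\delta$ consist of the forms vanishing on $X$, so that $\codim W=h_X(\delta)$. Then
$$X=\Bs(W)\setminus\Bs(W+x_0S_{\delta-1}),$$
and \eqref{eq:codim} applies to both terms.
\end{proof}

\begin{corollary}
Let $k=\overline{\F}_p$, let $X$ be as in Corollary \ref{cor:affine}, and let $g$ be a polynomial of degree at most $\delta$. If $\mathcal L_\psi$ is the Artin--Schreier $\overline\Q_\ell$-sheaf of a nontrivial additive character, then
$$\sum_i\dim H_c^i(X,g^*\mathcal L_\psi)\leq12\,c_Nh_X(\delta).$$
\end{corollary}

\begin{proof}
Consider $g:X\to\A^1$. Let $\mathcal F_q=R^qg_!\overline\Q_\ell$ have generic rank $r_q$, and set $r=\sum r_q$. Corollary \ref{cor:affine}, applied to a general fiber, gives $r\leq2c_Nh_X(\delta)$.

For a constructible sheaf $\mathcal F$ on $\A^1$, the total dimension of compactly supported cohomology is $b(\mathcal F)=2h_c^0+2h_c^2-\chi_c$, and $h_c^2$ is at most the generic rank. The differentials of the Leray spectral sequence land in the groups $H_c^2(\A^1,\mathcal F_q)$. Hence $\sum_q b(\mathcal F_q)\leq b(X)+2r$.

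Twisting $\mathcal F_q$ by $\mathcal L_\psi$ preserves $h^0_c$. It changes the Swan conductor at infinity by at most $r_q$, and so changes $\chi_c$ by at most $r_q$, by the Grothendieck--Ogg--Shafarevich formula. Thus $b(\mathcal F_q\otimes\mathcal L_\psi)\leq b(\mathcal F_q)+3r_q$. By the projection formula, the sum in the statement is at most $b(X)+5r$.
\end{proof}

The Hilbert function also controls the codimension of the loci where the Betti numbers jump.

\begin{corollary}
Suppose $k$ has characteristic zero. In the space $\E$ of systems of $N+1$ forms of degree $\delta$, the constructible set $\{g\mid b(X_g)\geq t\}$ has codimension at least $t/c_N$.
\end{corollary}

\begin{proof}
Let $T$ be a smooth irreducible locally closed subvariety of this set, and let $g\in T$ be general. Partition $\pi^{-1}(T)$ into smooth subvarieties and apply generic smoothness to each. We find that $T_gT$ lies in the image of $d\pi_{(x,g)}$ for every $x\in X_g$. So, for each such $x$, some covector $\xi_{x,y}$ as in \eqref{eq:conormal}, with $y\neq0$, annihilates $T_gT$.

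Choose $h_{X_g}(\delta)$ points of $X_g$ that impose independent conditions on $S_\delta$. The corresponding covectors are linearly independent. Hence $\codim T\geq h_{X_g}(\delta)\geq t/c_N$.
\end{proof}

We now take $k=\CC$ and $\ell=2$, and turn to real points. For a locally closed semialgebraic set $T$, let $\beta(T)$ be the total dimension of its singular homology with $\F_2$ coefficients. We keep $b(T)$ for compactly supported cohomology, so the two agree when $T$ is compact. For real polynomials $g_1,\dots,g_s$ and a sign vector $\sigma\in\{-1,0,1\}^s$, put
$$T_\sigma=\{x\in T\mid\operatorname{sign}g_i(x)=\sigma_i\text{ for all }i\}.$$
We allow $s=0$, in which case the only such set is $T$.

\begin{theorem}\label{thm:real}
Let $m\geq4+4\sum_i\deg g_i$, and let $Y\subset\R^N$ be cut out by real polynomials of degree at most $m$. Then
$$\sum_\sigma\beta(Y_\sigma)\leq32\,c_N\,h_Y(m).$$
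\end{theorem}

\begin{proof}
Write $h=h_Y(m)$, and let $A\subset Y$ be cut out by real polynomials of degree at most $m$. As in Corollary \ref{cor:affine}, $A$ is the difference of the real loci of two nested projective algebraic sets, each the base locus of a real linear system of codimension at most $h$. By the Smith inequality \cite{Thom}, the total $\F_2$ Betti number of the real locus of a real projective algebraic set is at most that of its complex locus. So $b(A)\leq2c_Nh$ by \eqref{eq:codim}. Consequently,
\begin{equation}\label{eq:realpiece}
b(A\setminus A')\leq4c_Nh\qquad\text{for any two such sets }A'\subset A.
\end{equation}

Next, let $G$ be a real polynomial of degree at most $m-2$. We claim that
\begin{equation}\label{eq:complement}
\beta(Y\setminus\{G=0\})\leq32\,c_Nh.
\end{equation}
For $\eta,R>0$ and either choice of sign, put $p=\pm G-\eta$ and $q=R^2-|x|^2$. The compact set $Y\cap\{p\geq0,\ q\geq0\}$ is stratified into four pieces, according to which of $p$ and $q$ vanish. Since $\deg pq\leq m$, each piece is open and closed in a set of the form \eqref{eq:realpiece}. Hence $Y\cap\{|G|\geq\eta,\ |x|\leq R\}$ has total Betti number at most $32c_Nh$. Every compact subset of $Y\setminus\{G=0\}$ lies in one of these sets, and homology is the direct limit over compact subsets. This proves \eqref{eq:complement}.

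We finish with the usual thickening of sign conditions; compare \cite{BPR}. Each $Y_\sigma$ has finite-dimensional homology. So we can choose $R$ large and $\eta$ small enough that, for every $\sigma$, the homology of
$$K_\sigma=\{x\in Y_\sigma\mid |x|<R,\text{ and }|g_i(x)|>\eta\text{ whenever }\sigma_i\neq0\}$$
maps onto that of $Y_\sigma$. For $0<\epsilon<\eta$, let
$$O_\sigma=\{x\in Y\mid |x|<R,\ \ \sigma_ig_i(x)>\eta\text{ if }\sigma_i\neq0,\ \ |g_i(x)|<\epsilon\text{ if }\sigma_i=0\}.$$
Being locally compact and locally contractible, $Y_\sigma$ is a retract of an open neighborhood in $\R^N$. By compactness, $O_\sigma$ lies in this neighborhood once $\epsilon$ is small. The inclusion $K_\sigma\subset Y_\sigma$ then factors through $O_\sigma$, so $\beta(Y_\sigma)\leq\beta(O_\sigma)$.

The sets $O_\sigma$ are pairwise disjoint. They are open and closed in $Y\setminus\{G=0\}$, where
$$G=(R^2-|x|^2)\prod_i(g_i^2-\epsilon^2)(g_i^2-\eta^2).$$
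As $\deg G\leq m-2$, the theorem follows from \eqref{eq:complement}.
\end{proof}

\begin{corollary}\label{cor:walsh}
Let $V\subset\CC^N$ be an irreducible variety of dimension $n$, let $m\geq4+4\sum_i\deg g_i$, and let $X\supset V$ be the zero set of all polynomials of degree at most $m$ vanishing on $V$. Then
$$\sum_\sigma\beta(X(\R)_\sigma)\leq32\,c_N\deg(V)\binom{m+n}{n}.$$
If $m\geq\delta(V)$, then $V$ is an irreducible component of $X$. If $V$ is cut out in degree at most $m$, then $X=V$. In all cases, the same number bounds the sum over $\sigma$ of the ranks of the maps
$$H_*(V(\R)_\sigma,\F_2)\longrightarrow H_*((\R^N)_\sigma,\F_2).$$
\end{corollary}

\begin{proof}
The set $Y=X(\R)$ is cut out by the real and imaginary parts of the equations of $X$, and $h_Y(m)\leq h_X(m)=h_V(m)$. The inequality therefore follows from Theorems \ref{thm:real} and \ref{thm:chardin}. The next two assertions hold by the definition of $X$. The last holds because each map factors through $H_*(X(\R)_\sigma,\F_2)$.
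\end{proof}

\section{Examples and further questions}\label{sec:further}

\begin{example}\label{ex:ci}
Let $X\subset\P^N$ be a smooth complete intersection of $e$ hypersurfaces of degree $\delta$. As $\delta\to\infty$, we have $b(X)\sim\binom{N-1}{e-1}\delta^N$. On the other hand, the equivalence is at most $\delta^N$, and $h_X(\delta)\sim\delta^N/N!$. Taking $e$ close to $N/2$ shows that the constant in Theorem \ref{thm:equivalence} must be at least $2^{N-1}/N$. It also shows that the constant in Theorem \ref{thm:main} must be at least $2^{N-1}(N-1)!\geq N!$.
\end{example}

One might hope that Corollary \ref{cor:walsh} holds for $V$ itself as soon as $m\geq\delta(V)$. This fails already for surfaces, so the auxiliary set $X$ is needed.

\begin{example}
Let $T_a$ denote the Chebyshev polynomial of degree $a$, so that $T_a\circ T_b=T_{ab}$. Fix $r\geq3$, let $q\geq2$, and put $a=q^r$ and $b=(q+1)^r$. Let $V\subset\CC^{2r+4}$ be the closure of the surface with coordinates
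$$z_1=T_a(t),\quad z_2=T_b(t),\quad s,\quad u_i=s\,T_{q^i}(t)\ \ (0\leq i\leq r),\quad w_i=s\,T_{(q+1)^i}(t)\ \ (1\leq i\leq r).$$
The parametrization has bidegree $(b,1)$ in $(t,s)$, so $\deg V\leq2b$. Put $w_0=u_0$. On the open set $s\neq0$, the surface is defined by
$$s^{q-1}u_{i+1}=s^qT_q(u_i/s),\qquad s^qw_{i+1}=s^{q+1}T_{q+1}(w_i/s),\qquad sz_1=u_r,\qquad sz_2=w_r,$$
for $0\le i<r$. Hence $\delta(V)\leq q+1$, and $\deg(V)\,\delta(V)^2=O_r(q^{r+2})$.

Scaling $s,u_i,w_i$ to zero retracts $V(\R)$ onto the real points of the plane Chebyshev curve $(T_a(t),T_b(t))$. This curve has $(a-1)(b-1)/2$ real crossings. They come from the pairs of parameters $t=\cos(i\pi/a\pm j\pi/b)$ with $i,j\geq1$ and $i/a+j/b<1$. Thus
$$\dim H_1(V(\R),\F_2)\geq\tfrac12(a-1)(b-1)\sim\tfrac12q^{2r},$$
which grows faster than $q^{r+2}$.
\end{example}

Example \ref{ex:ci} determines our constants only up to exponential factors.

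\begin{problem}
Find the best constants in Theorems \ref{thm:main} and \ref{thm:equivalence}. Are they attained asymptotically by complete intersections?
\end{problem}

Our argument is cohomological and gives no information about fundamental groups.

\begin{problem}
Let $X\subset\P^N_{\CC}$ be cut out by forms of degree $\delta$. Is $X$ homotopy equivalent to a CW complex with $O_N(h_X(\delta))$ cells?
\end{problem}

\end{document}
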